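# A roughening transition for three-dimensional Ising, Potts and percolation interfaces with anisotropic couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nearest-neighbour random-cluster model on the cubic lattice, with any real $q\ge1$ and with vertical couplings a fixed large multiple of the horizontal ones. We prove that the horizontal Dobrushin interface has a roughening transition strictly inside the ordered phase. At low temperature the interface is rigid. On an interval of higher temperatures the bulk is still ordered, but the height of the interface has variance of order $\log L$ and the Dobrushin state is translation invariant. This covers Bernoulli percolation, the Ising model and all Potts models.

## 1. Introduction

### Previous results

Dobrushin [D] proved that the horizontal interface of the three-dimensional Ising model is rigid at low temperature. Van Beijeren [vB] extended this up to the critical temperature of the planar model. It has been predicted since the 1970s [WGL] that rigidity is lost at a *roughening transition* strictly inside the ordered phase. The predicted phase diagram for all anisotropies is described in [ÇB].

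Gielis and Grimmett [GG] proved rigidity for all random-cluster models with $q\ge1$ and $p$ close to $1$. They called it a major open question whether rigidity persists throughout the supercritical phase, and proposed percolation as a test case for roughening. The best results known to us are the following.

- The rigid phase is understood in fine detail [GL, CL].
- Fröhlich and Spencer [FS] proved roughening for two-dimensional height functions, including the solid-on-solid (SOS) model. This is the Ising model with *infinite* vertical coupling, which has no overhangs and no bulk fluctuations. For later work on height functions see [La, OS, DEG].
- Jiang and Lang [JL] proved that the Ising model has no roughening transition in dimensions $d\ge4$.
- Laslier and Lubetzky [LL] proved that *tilted* three-dimensional Ising interfaces converge to the Gaussian free field at low temperature. They record that the roughening prediction for the horizontal interface remains unproved.

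To our knowledge, a roughening transition has not been proved for any $q$ and any finite couplings on the cubic lattice. We prove it for every $q\ge1$ and every sufficiently large finite ratio of the couplings.

### The model

The vertex set is $\mathbb Z^2\times(\mathbb Z+\frac12)$. An edge $b$ has parameter $p_b=1-\mathrm e^{-J}$ if it is horizontal and $p_b=1-\mathrm e^{-K}$ if it is vertical.

Let $\Lambda=\Lambda_L=\{-L,\dots,L\}^2$, and consider the edges with an endpoint in the box $\Lambda\times[-M,M]$. Identify the outside vertices of positive height to a single vertex $\top$, and those of negative height to a single vertex $\bot$. As in [GG], give a configuration $\omega$ the weight

$$\mathbf 1\{\top\not\leftrightarrow\bot\}\;q^{\#\text{clusters}(\omega)}\prod_b p_b^{\omega_b}(1-p_b)^{1-\omega_b}.$$

We locate the interface over $x\in\Lambda$ by the two integers

$$H^\bot(x)=\max\{z:(x,z)\leftrightarrow\bot\}+\tfrac12,\qquad H^\top(x)=\min\{z:(x,z)\leftrightarrow\top\}-\tfrac12 .$$

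Let $\mathbb P_L$ be the limit as $M\to\infty$ of the law of $(\omega,H^\bot,H^\top)$. Let $\phi^1$ be the infinite-volume wired random-cluster measure, which is translation invariant [Gr].

For integer $q\ge2$, give the cluster of $\top$ colour $1$, the cluster of $\bot$ colour $2$, and every other cluster an independent uniform colour. This is the Potts model with couplings $(J,J,K)$ and Dobrushin boundary conditions. Write $\mu^{12}_L$ for its limit as $M\to\infty$, and $\mu^1,\mu^2$ for the infinite-volume states with boundary colour $1$ and $2$. For $q=2$ this is the Ising model with couplings $(J/2,J/2,K/2)$.

### Results

**Theorem 1.** *There are absolute constants $C_0,C,c>0$ and $0<J_0<J_1$ with the following property. Suppose that $q\ge1$, $J>0$ and*

$$K\ge C_0+\log q+200\log^+(1/J).\tag{1}$$

*Then the limits $M\to\infty$ above exist, and the following hold.*

**(a) Order.** *$\phi^1(v\leftrightarrow\infty)\ge 9/10$ for every vertex $v$.*

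**(b) Rough phase.** *If $J\le J_0$, then for $H\in\{H^\bot,H^\top\}$ and $L\ge C$,*

$$\sup_k\mathbb P_L(H(0)=k)\le\frac{C}{\sqrt{\log L}},\qquad c\log L\le \operatorname{Var}_L H(0)\le \frac{C}{J^2}\log L .$$

*As $L\to\infty$, the law of $\omega$ under $\mathbb P_L$ converges to $\phi^1$. For integer $q\ge2$, $\mu_L^{12}\to\frac12(\mu^1+\mu^2)$.*

**(c) Rigid phase.** *If $J\ge J_1$, then $\mathbb P_L(H^\bot(x)=H^\top(x)=0)\ge9/10$ for all $L$ and $x\in\Lambda_L$. No limit point of the law of $\omega$, or of $\mu_L^{12}$, is translation invariant.*

Now fix an anisotropy $\alpha$ and put $(J,K)=(\beta,\alpha\beta)$. Let $\beta_c$ be the bulk critical point, and let $\beta_\alpha=200(\log\alpha)/\alpha$. If $\alpha$ is large, then $\beta_\alpha<J_0$ and (1) holds for every $\beta\ge\beta_\alpha$. Let $\beta_R$ be the supremum of the $\beta\ge\beta_\alpha$ at which $H^\bot(0)$ is not tight as $L\to\infty$. Theorem 1 gives:

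**Corollary 2 (roughening transition).** *For every $q\ge1$ and $\alpha\ge\alpha_0(q)$,*

$$\beta_c\le\beta_\alpha<J_0\le\beta_R\le J_1 .$$

*The interface is logarithmically rough for $\beta\in[\beta_\alpha,J_0]$ and rigid for $\beta\ge J_1$.*

For these models, therefore, the question of [GG] has a negative answer for every $q\ge1$, including percolation. We do not treat the isotropic case $\alpha=1$, which remains open. Nor do we prove roughness at every $\beta\in(\beta_c,\beta_R)$.

### Outline

Section 3 proves that high-temperature delocalization of the SOS model survives small many-body perturbations. These need not be convex or of finite range, and need not be pointwise small compared with the SOS weight. Sections 4 and 5 show that the interface, with its overhangs and its interaction with the bulk, is exactly such a model. Section 6 proves Theorem 1.

Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line.

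## 2. Notation and tools

Let $E$ be the set of edges of $\mathbb Z^2$ with an endpoint in $\Lambda$, each with a fixed orientation. For an edge set $X$, let $V(X)$ be its set of endpoints. Put $\bar\Lambda=V(E)$ and $\partial\Lambda=\bar\Lambda\setminus\Lambda$.

A *height function* is a map $h:\bar\Lambda\to\mathbb Z$ that vanishes on $\partial\Lambda$. For a summable $F:\mathbb Z^E\to[0,\infty)$, put $Z_F=\sum_hF(\nabla h)$ and $P_F(h)=F(\nabla h)/Z_F$.

Write $\hat F(\theta)=\sum_\eta F(\eta)\mathrm e^{i\langle\theta,\eta\rangle}$. The gradients of height functions form a subgroup of $\mathbb Z^E$. Let $\mathbb T\subset(\mathbb R/2\pi\mathbb Z)^E$ be its annihilator, with Haar probability measure. Then

$$Z_F=\int_{\mathbb T}\hat F .\tag{2}$$

Let $g_\kappa(n)=\mathrm e^{-\kappa n^2}$ and $\delta(n)=\mathbf 1\{n=0\}$.

### The discrete Gaussian model

We use the following theorem of Fröhlich and Spencer [FS]; see [W, GS] for zero boundary conditions.

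> There are $\kappa,c>0$ such that, for $G_0=\bigotimes_{e\in E}g_{2\kappa}$ and all $L\ge2$, the variance of $h_0$ under $P_{G_0}$ is at least $c\log L$.

We fix this $\kappa$.

**Lemma 3.** $P_{G_0}(h_0=0)\le C/\sqrt{\log L}$.

*Proof.* Let $p_k=P_{G_0}(h_0=k)$. Following [S], we show that this sequence is log-concave. The weight $G_0(\nabla h)$ is log-supermodular on $\mathbb Z^{\bar\Lambda}$. Apply the Ahlswede–Daykin four functions theorem to the sets $\{h|_{\partial\Lambda}=0,\ h_0=k+1\}$ and $\{h|_{\partial\Lambda}=1,\ h_0=k\}$. This gives $p_{k+1}p_{k-1}\le p_k^2$.

The sequence is symmetric, so it decreases for $k\ge0$. With $n=\lceil3/p_0\rceil$ we have $p_n\le1/n\le p_0/3$. Log-concavity then gives $p_k\le p_03^{-\lfloor k/n\rfloor}$ for $k\ge0$. Hence the variance is at most $Cp_0n^3\le C/p_0^2$. ∎

### Cluster expansion

Consider a countable set of polymers with a reflexive, symmetric incompatibility relation $\not\sim$ and real activities $\xi$. A *cluster* $\mathcal C$ is a finite multiset of polymers with connected incompatibility graph. Write $\xi^{\mathcal C}$ for the product of its activities and $\varphi(\mathcal C)$ for its Ursell coefficient. We use the Kotecký–Preiss theorem [KP, U].

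> Suppose that $a\ge0$ and $\sum_{\gamma'\not\sim\gamma}|\xi(\gamma')|\mathrm e^{a(\gamma')}\le a(\gamma)$ for all $\gamma$. Then $\sum_{\mathcal C\not\sim\gamma}|\varphi(\mathcal C)\xi^{\mathcal C}|\le a(\gamma)$. For any set of polymers with $\sum|\xi|\mathrm e^a<\infty$, the partition function equals $\exp\sum_{\mathcal C}\varphi(\mathcal C)\xi^{\mathcal C}$, summed over clusters from that set.

For $S\subset E$, a *packing of $S$* is a family $\mathcal X$ of vertex-disjoint, nonempty, connected subsets of $S$. Given activities $\xi_X$, put $\Xi_S=\sum_{\mathcal X}\prod_{X\in\mathcal X}\xi_X$, summed over packings of $S$.

**Lemma 4.** *There is an absolute constant $\zeta>0$ such that, if the $\xi_X$ are real and $|\xi_X|\le\zeta^{|X|}$, then $\Xi_S>0$ and $\frac12\le\Xi_{S\cup e}/\Xi_S\le2$. Moreover, for each edge $e$,*

$$\sum_{\mathcal C=\{X_1,\dots,X_n\}:\ e\in\bigcup X_i}n^2\,|\varphi(\mathcal C)|\,\zeta^{\sum|X_i|}\le\tfrac12 .$$

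*Proof.* At most $C^n$ connected sets of $n$ edges contain a given vertex. So for small $\zeta$ the criterion holds with activities $(4\zeta)^{|X|}$ and $a(X)=|V(X)|/4$. Apply its conclusion to the polymer $\{e\}$, and use $n^2\le4^n$ and $\frac12<\log2$. ∎

We also need a standard tree bound.

**Lemma 5.** *Let the vertices $o$ of a countable graph have weights $\xi(o),a(o)\ge0$ with $\sum_{o'\text{ adjacent to }o}\xi(o')\mathrm e^{a(o')}\le a(o)$. Then the sum of $\prod_{o'\in\mathcal S}\xi(o')$ over finite connected sets $\mathcal S\ni o$ is at most $\xi(o)\mathrm e^{a(o)}$.*

*Proof.* Let $T_n(o)$ be the total weight of the finite trees rooted at $o$ of depth at most $n$, omitting the weight of the root. Then $T_0=1$, and by induction $T_{n+1}(o)\le\prod_{o'}(1+\xi(o')T_n(o'))\le\mathrm e^{a(o)}$, the product being over neighbours of $o$. Every connected set has a spanning tree. ∎

## 3. Delocalization of perturbed SOS models

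Let $J_e\in[J,2J]$ and $v_e(n)=\mathrm e^{-J_e|n|}$. For each nonempty connected $X\subset E$, let $w_X:\mathbb Z^X\to[0,\infty)$ be even, meaning $w_X(-\eta)=w_X(\eta)$. Put

$$F(\eta)=\sum_{\mathcal X\text{ packing of }E}\ \prod_{X\in\mathcal X}w_X(\eta_X)\prod_{e\notin\bigcup\mathcal X}v_e(\eta_e).\tag{3}$$

**Theorem 6.** *There are absolute constants $J_0\in(0,1)$ and $c_1>0$ such that, if $J\le J_0$ and*

$$\sum_\eta w_X(\eta)\,(1+|\eta|_1^2)\le(c_1J)^{|X|}\quad\text{for all }X,\tag{4}$$

*then for all $L\ge2$,*

$$\sup_kP_F(h_0=k)\le \frac{C}{\sqrt{\log L}},\qquad E_F[h_0^2]\le \frac{C}{J^{2}}\log L.$$

### 3.1 A comparison principle

Let $F,G\ge0$ be summable functions on $\mathbb Z^I$, with $I$ finite and $G$ even. Write $F\succ G$ if the kernel

$$(a,b)\mapsto F(a+b)\,G(a-b)$$

is positive semidefinite on every coset of $\mathbb Z^I$ in $(\frac12\mathbb Z)^I$. This relation is preserved by tensor products. The next lemma uses Ginibre's duplication of variables [Gi].

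**Lemma 7.** *If $F\succ G$ on $\mathbb Z^E$ and $Z_F,Z_G>0$, then $P_F(h_0=k)\le P_G(h_0=0)$ for all $k$.*

*Proof.* Write a pair of height functions as $(a+b,a-b)$, where $a$ and $b$ lie in the same coset of $\mathbb Z^\Lambda$ in $(\frac12\mathbb Z)^\Lambda$. Then $Z_FZ_G\,[P_G(h_0=0)-P_F(h_0=k)]$ equals

$$\sum_{\text{cosets}}\ \sum_{a,b}F(\nabla a+\nabla b)\,G(\nabla a-\nabla b)\,\big[\mathbf 1\{a_0=b_0\}-\mathbf 1\{a_0=k-b_0\}\big].$$

The bracket is a positive semidefinite kernel, because in the variables $a_0,b_0$ it is the identity minus a reflection. By the Schur product theorem, the summand is a positive semidefinite kernel on each coset. It is absolutely summable, so its sum is nonnegative. ∎

Put $s_0=\min\hat g_\kappa$, which is positive by Poisson summation. The kernel $g_\kappa(a-b)$ is at least $s_0$ times the identity as an operator on $\ell^2$.

**Lemma 8.** *The following relations hold.*

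1. *$B\succ\delta^{\otimes I}$ for every summable $B\ge0$ on $\mathbb Z^I$, and $g_\kappa\succ g_\kappa$.*
2. *$g_\kappa+s_0\delta\succ g_{2\kappa}$.*
3. *If $J_0$ is small, $J\le J_0$ and $0\le s\le J$, then $v_e-s\delta\succ g_\kappa$.*

*Proof.* In 1, the first kernel is diagonal and nonnegative. The second is $\mathrm e^{-2\kappa a^2}\mathrm e^{-2\kappa b^2}$.

For 2, multiply the kernel by $\mathrm e^{2\kappa a^2}\mathrm e^{2\kappa b^2}$. It becomes $g_\kappa(a-b)+s_0\mathrm e^{-4\kappa a^2}\mathbf 1\{a=-b\}$. The second term has operator norm at most $s_0$.

For 3, multiply the kernel by $\mathrm e^{J_e|a|}\mathrm e^{J_e|b|}$. It becomes

$$\mathrm e^{J_e(|a|+|b|-|a+b|)}g_\kappa(a-b)-s\,\mathrm e^{2J_e|a|-4\kappa a^2}\mathbf 1\{a=-b\}.$$

Since $0\le|a|+|b|-|a+b|\le|a-b|$, this differs from $g_\kappa(a-b)$ by an operator of norm at most

$$\sum_n(\mathrm e^{2J|n|}-1)g_\kappa(n)+J\mathrm e^{J^2/\kappa}.$$

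This is less than $s_0$ for small $J$. ∎

### 3.2 Proof of Theorem 6

Set $r=s_0/\hat g_\kappa(0)\le1$, $s=rJ/12$ and $c_1=r\zeta/12$. Note that

$$\hat v_e(\theta)=\frac{\sinh J_e}{\cosh J_e-\cos\theta}\ge\frac J3 .$$

**Step 1: freezing a random set of edges.** Write $v_e=f_e+s\delta$, so that $f_e\ge0$ and $\hat f_e\ge J/4$. Expand (3) accordingly. Let $S$ consist of $\bigcup\mathcal X$ and the edges at which the term $s\delta$ is chosen. Then $F=\sum_SF_S$, where

$$F_S=B_S\otimes\bigotimes_{e\notin S}f_e,\qquad B_S=\sum_{\mathcal X\text{ packing of }S}\ \bigotimes_{X\in\mathcal X}w_X\otimes\bigotimes_{e\in S\setminus\bigcup\mathcal X}s\delta\ \ge0 .$$

Define $G_S=\delta^{\otimes S}\otimes g_\kappa^{\otimes(E\setminus S)}$ and $Q(S)=P_{G_S}(h_0=0)$. By Lemma 8, $F_S\succ G_S$, and $G_S\succ G_{S'}$ whenever $S\subset S'$. By Lemma 7, $Q$ is increasing and

$$P_F(h_0=k)\le\sum_S\nu(S)Q(S),\qquad\text{where }\nu(S)=Z_{F_S}/Z_F .\tag{5}$$

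**Step 2: the frozen set is sparse.** We have $\hat B_S=s^{|S|}\Xi_S$, with activities $\hat w_X(\theta)/s^{|X|}$. These are real because $w_X$ is even. By (4) they are bounded in absolute value by $\zeta^{|X|}$. Lemma 4 gives, for $e\notin S$ and all $\theta$,

$$0<\hat F_{S\cup e}\le\frac{2s}{J/4}\,\hat F_S\le r\hat F_S .$$

By (2), $\nu(S\cup e)\le r\,\nu(S)$.

**Step 3: removing the frozen set.** This step is a version of the Wells-inequality argument of [DG, DEG]. Let

$$G_*=\bigotimes_{e\in E}(g_\kappa+s_0\delta)=\sum_Ss_0^{|S|}G_S,\qquad\nu_*(S)=s_0^{|S|}Z_{G_S}/Z_{G_*}.$$

Since $0<\hat g_\kappa\le\hat g_\kappa(0)$, identity (2) gives $\nu_*(S\cup e)\ge r\,\nu_*(S)$ for $e\notin S$.

Reveal the edges one at a time. The conditional probability that the next edge lies in $S$ is at most $r/(1+r)$ under $\nu$, and at least $r/(1+r)$ under $\nu_*$. So $\nu_*$ stochastically dominates $\nu$. By (5) and Lemmas 8, 7 and 3,

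$$P_F(h_0=k)\le\sum_S\nu_*(S)Q(S)=P_{G_*}(h_0=0)\le P_{G_0}(h_0=0)\le \frac{C}{\sqrt{\log L}}.$$

**Step 4: the upper bound.** We use positivity of the dual weight, as in [EL]. From (3),

$$\hat F=\Xi_E\prod_e\hat v_e,\qquad\text{now with activities }\ \xi_X=\hat w_X\Big/\prod_{e\in X}\hat v_e .\tag{6}$$

Let $\chi\in\mathbb R^E$ be the gradient of the Dirichlet Green function of $\Lambda$ with pole $0$. Then $\langle\chi,\nabla h\rangle=h_0$ and $|\chi|_2^2\le C\log L$. Let $D$ denote differentiation in $\theta$ in the direction $\chi$.

The function $1/\hat v_e$ and its first two derivatives are bounded by $3/J$. By (4) and the product rule, for $i=0,1,2$,

$$|D^i\xi_X|\le(|X|+1)^2(3c_1)^{|X|}\max_{e\in X}|\chi_e|^i\le\zeta^{|X|}\max_{e\in X}|\chi_e|^i .$$

So $\hat F>0$ by Lemma 4. Differentiating the cluster expansion term by term, the same lemma gives $|D^2\log\Xi_E|\le|\chi|_2^2$.

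Also $\log\hat v_e(\theta)=\text{const}+2\sum_{n\ge1}n^{-1}\mathrm e^{-nJ_e}\cos n\theta$, so $|(\log\hat v_e)''|\le2/J^2$. Therefore

$$-D^2\hat F\le-\hat F\,D^2\log\hat F\le3J^{-2}|\chi|_2^2\,\hat F .$$

By (2), $Z_F\,E_F[h_0^2]=-\int_{\mathbb T}D^2\hat F\le3J^{-2}|\chi|_2^2\,Z_F$. ∎

## 4. A polymer representation of the random-cluster model

From now on assume (1). Put

$$p=1-\mathrm e^{-J},\quad\varepsilon=\frac1{\mathrm e^K-1},\quad u=\min(J,1),\quad\rho=(q\varepsilon)^{1/50},\quad\tau=\frac{500\rho}{u^2}.$$

By (1), $\rho\le c_0u^4$ and $\tau\le500c_0u^2$. The absolute constant $c_0$ can be made as small as needed by increasing $C_0$.

When $J$ is small, most horizontal edges are closed, so the plaquette contours of [GG] are not sparse. We build contours around the closed vertical edges instead.

### 4.1 Patterns

For $x\in\mathbb Z^2$ and $k\in\mathbb Z$, write $(x,k)$ for the vertical edge joining $(x,k\pm\frac12)$. The horizontal edges above an edge $e$ of $\mathbb Z^2$ form the *stack* over $e$. An *interval* is a finite set of at least two consecutive edges of a stack. Its top and bottom edges are its *ends*.

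The vertical edge $(x,k)$ *touches* an interval over $e$ if $x\in e$ and $k$ lies between the heights of the ends.

A *piece* $o$ is a vertical edge or an interval, and $|o|$ is its number of edges. Two pieces are *adjacent* if one touches the other, or if they are intervals with a common end.

Let $X$ be a connected edge set of $\mathbb Z^2$. An *$X$-pattern* is a finite set of vertical edges over $V(X)$, called *cuts*, and of intervals over $X$, such that:

- two distinct intervals are disjoint or meet only in a common end;
- each cut $(x,k)$ touches an interval over each $e\in X$ that contains $x$;
- each interval is touched by a cut.

The *support* $\operatorname{supp}\gamma$ of a pattern $\gamma$ is the union of its intervals. Put $\|\gamma\|=\sum_{o\in\gamma}|o|$. If $\gamma$ is connected, the heights in its support are consecutive. So its vertical extent is at most $|\operatorname{supp}\gamma|\le\|\gamma\|$.

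A real function $j$ on the cuts of a pattern is *balanced* if, for each interval $I$ of the pattern, over $xy$ say,

$$\sum_{(x,k)\text{ touching }I}j(x,k)=\sum_{(y,k)\text{ touching }I}j(y,k).$$

Summing over the intervals of a stack shows that $\sum_kj(x,k)$ is the same for all $x\in V(X)$. Call this common value the *total* $t(j)$. Put

$$f_j(x,z)=\sum_{k<z}j(x,k).$$

Let $d(\gamma)$ be the dimension of the space of balanced functions of total $0$. The balance equations decouple over the connected components of a pattern.

A *bulk polymer* is a nonempty connected pattern over the whole edge set of $\mathbb Z^2$. All its balanced functions have total $0$. It is *over $\Lambda$* if its cuts are.

An *interface* is a connected $E$-pattern that has a balanced function of total $1$, and whose cuts over $\partial\Lambda$ are exactly the edges $(y,0)$, $y\in\partial\Lambda$.

Two patterns are *compatible* if their supports are disjoint. For a bulk polymer or an interface, define

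$$w(\gamma)=\varepsilon^{n(\gamma)}q^{d(\gamma)}\prod_{b\in\operatorname{supp}\gamma}\begin{cases}p&\text{if $b$ is an end,}\\ \mathrm e^{-J}&\text{otherwise.}\end{cases}\tag{7}$$

Here $n(\gamma)$ is the number of cuts, not counting the boundary cuts of an interface.

### 4.2 The pattern of a configuration

Extend a configuration in the box to all edges over $\bar\Lambda$ and $E$, as follows. The missing horizontal edges are independently open with probability $p$. The missing vertical edges are open, except for $(y,0)$ with $y\in\partial\Lambda$. Almost surely these edges connect the outside vertices into exactly the two classes $\top$ and $\bot$.

The *pattern of $\omega$* consists of its closed vertical edges, together with every interval over $E$ that is touched by one of them, has open ends, and is otherwise closed.

**Lemma 9.** *On the event $\top\not\leftrightarrow\bot$, the components of this pattern are one interface $\Gamma$ and some bulk polymers $\gamma_i$ over $\Lambda$.*

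1. *Their law is proportional to $w(\Gamma)\prod_iw(\gamma_i)$, on pairwise compatible families with all cuts at heights in $[-M,M]$. Given the family, the horizontal edges outside the supports are independently open with probability $p$.*
2. *Two vertices are connected if and only if every $f_j$, with $j$ balanced, takes the same value at both. Here $f_j(\bot)=0$ and $f_j(\top)=t(j)$.*
3. *With $j$ ranging only over the balanced functions on $\Gamma$,*

$$H^\bot(x)=\max\{z:f_j(x,z)=0\ \forall j\}+\tfrac12,\qquad H^\top(x)=\min\{z:f_j(x,z)=t(j)\ \forall j\}-\tfrac12.\tag{8}$$

*Proof.* A function that vanishes far below and is constant along open vertical edges has the form $f_j$, where $j$ records its jumps at the cuts. The difference $f_j(x,z)-f_j(y,z)$ vanishes at every open edge of the stack over $xy$ if and only if its increments between consecutive open edges vanish. These are the balance equations.

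So $j\mapsto f_j$ identifies the balanced functions with the functions that are constant on open clusters and vanish at $\bot$. This proves 2. It also shows that the number of clusters is one more than the dimension of the space of balanced functions.

By 2, $\top\not\leftrightarrow\bot$ if and only if some component $\Gamma$ has a balanced function of nonzero total. Such a component has a cut in every column. It therefore contains all the boundary cuts, and the other components are bulk polymers. The number of clusters is then $2+d(\Gamma)+\sum_id(\gamma_i)$.

Distinct components have disjoint supports. Conversely, a given compatible family is the family of components exactly when its cuts are the closed vertical edges and its intervals have open ends and are otherwise closed. This proves 1.

For 3, let $j$ be balanced on some $\gamma_i$. No cut of $\gamma_i$ touches an interval $I$ of $\Gamma$, and the ends of $I$ are open. So $f_j$ is constant on the vertices of the edges of $I$. Since $\Gamma$ is connected and reaches $\partial\Lambda$, it follows that $f_j$ vanishes at both endpoints of every cut of $\Gamma$. The extrema in (8) are attained at such endpoints, so 3 follows from 2. ∎

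The same proof gives 1 and 2 for the wired measure in the box. In that case there are no boundary cuts and no $\Gamma$.

### 4.3 Estimates in the bulk

Give each piece the activity $\xi(o)=\rho\,\mathrm e^{2-u|o|/4}$. At most $4\ell|o|$ pieces of size $\ell$ are adjacent to $o$. At most $\ell$ intervals of size $\ell$ contain a given horizontal edge $b$. Since $\sum_\ell\ell\,\mathrm e^{-u\ell/8}\le64/u^2$,

$$\sum_{o'\text{ adjacent to }o}\xi(o')\mathrm e^{u|o'|/8}\le4\tau|o|,\qquad\sum_{I\ni b}\xi(I)\mathrm e^{u|I|/8}\le\tau.\tag{9}$$

So Lemma 5 applies with $a(o)=u|o|/8$.

Let $\pi$ denote the projection of a set of horizontal edges to $\mathbb Z^2$, and write $\pi(\gamma)=\pi(\operatorname{supp}\gamma)$. The product in (7) is at most $\prod_{o\in\gamma}\mathrm e^{2-u|o|}$. A bulk polymer with $n$ cuts has at most $5n$ pieces, and it satisfies $|\pi(\gamma)|\le4n$ and $d(\gamma)\le n$. Hence

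$$w(\gamma)\,\rho^{-11|\pi(\gamma)|}\,\mathrm e^{3u\|\gamma\|/4}\le\prod_{o\in\gamma}\xi(o).$$

By Lemma 5 and (9),

$$\sum_{\gamma:\ b\in\operatorname{supp}\gamma}w(\gamma)\,\rho^{-11|\pi(\gamma)|}\,\mathrm e^{3u\|\gamma\|/4}\le\tau.\tag{10}$$

Similarly $w(\Gamma)\le\rho^{-5|\partial\Lambda|}\prod_{o\in\Gamma}\xi(o)$. So $\sum_\Gamma w(\Gamma)<\infty$ for each $L$.

By (10), the Kotecký–Preiss criterion holds for the activities $w(\gamma)\rho^{-11|\pi(\gamma)|}\mathrm e^{u\|\gamma\|/2}$, with $a(\gamma)=\tau|\operatorname{supp}\gamma|$. We may include single horizontal edges as polymers of activity zero. Writing $A(\mathcal C)$ for the union of the supports in a cluster, we obtain

$$\sum_{\mathcal C:\ b\in A(\mathcal C)}|\varphi(\mathcal C)|\,w^{\mathcal C}\,\rho^{-11|\pi(A(\mathcal C))|}\,\mathrm e^{u|A(\mathcal C)|/2}\le\tau.\tag{11}$$

Call a set $A$ a *decoration* if $A=A(\mathcal C)$ for some cluster of bulk polymers over $\Lambda$. Then $\pi(A)$ is connected. Let $\Phi(A)$ and $\bar\Phi(A)$ be the sums of $\varphi(\mathcal C)w^{\mathcal C}$ and of $|\varphi(\mathcal C)|w^{\mathcal C}$ over these clusters. Both are invariant under vertical translations and under the reflection $z\mapsto-z$.

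In the finite box, the probability of $\Gamma$ is proportional to $w(\Gamma)$ times a ratio of bulk partition functions. The numerator counts families compatible with $\Gamma$, and the denominator counts all families. This ratio is at most $1$, and it converges as $M\to\infty$ by (11). By dominated convergence, the law of $\Gamma$ converges in total variation to the law proportional to

$$W(\Gamma)=w(\Gamma)\exp\Big(-\sum_{A\cap\operatorname{supp}\Gamma\ne\emptyset}\Phi(A)\Big).\tag{12}$$

## 5. The interface is a perturbed SOS model

Sample $\Gamma$ from (12). Call a column *single* if it contains one cut of $\Gamma$, and *multiple* otherwise.

In a single column, $H^\bot(x)$ and $H^\top(x)$ both equal the height of the cut, and we call this value $h_x$. In a multiple column, choose $h_x$ to be $H^\bot(x)$ or $H^\top(x)$ by an independent fair coin.

**Proposition 10.** *The law of $h$ is $P_F$ for some $F$ of the form (3), with $J_e\in[J,2J]$ and with even weights $w_X\ge0$ satisfying*

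$$\sum_\eta w_X(\eta)\le(30\rho)^{|X|},\qquad\sum_\eta w_X(\eta)(1+|\eta|_1^2)\le(Cc_0u^2)^{|X|}.$$

*Proof.* **Step 1: making the bulk interaction positive.** We use a device familiar from the study of planar interfaces [DKS]. For an edge $b$ over $e$, put $\lambda_e=\lambda_b=\sum_{A\ni b}\bar\Phi(A)$. This does not depend on the height of $b$, and $\lambda_e\le\tau\le u$. Put $J_e=J+\lambda_e$.

For a decoration $A$ that meets $\operatorname{supp}\Gamma$, define

$$\psi(A)=\exp\big(\bar\Phi(A)\,|A\cap\operatorname{supp}\Gamma|-\Phi(A)\big)-1 .$$

By (11), $|A|\bar\Phi(A)\le\tau/u\le\frac12$, so $0\le\psi(A)\le4|A|\bar\Phi(A)$. Then

$$W(\Gamma)=w(\Gamma)\prod_{b\in\operatorname{supp}\Gamma}\mathrm e^{-\lambda_b}\ \sum_{\mathcal A}\prod_{A\in\mathcal A}\psi(A),$$

where $\mathcal A$ ranges over finite sets of decorations that meet $\operatorname{supp}\Gamma$. This defines a probability measure on *decorated interfaces*, that is, on triples consisting of $\Gamma$, $\mathcal A$ and the coins.

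**Step 2: decomposition into blocks.** Call $e\in E$ *irregular* if it has a multiple endpoint or lies in $\pi(A)$ for some $A\in\mathcal A$. Call it *regular* otherwise. The connected components of the set of irregular edges form a packing $\mathcal X$.

Fix a balanced function $j$ on $\Gamma$ of total $1$. It equals $1$ on the cut of every single column. So over a regular edge $xy$, the cuts $(x,h_x)$ and $(y,h_y)$ touch the same interval, and $\Gamma$ has no other interval there.

For $X\in\mathcal X$, the cuts of $\Gamma$ over $V(X)$ and its intervals over $X$ form an $X$-pattern. We claim that this pattern is connected.

The restriction of $j$ to one of its components has nonzero total. That component has a cut in every column of $V(X)$, so it contains the cuts of all single columns in $V(X)$. Now take a cut in a multiple column of $V(X)$, and follow a path in $\Gamma$ from it to a boundary cut. Every edge at a multiple column is irregular. So the path stays in the $X$-pattern up to and including its first cut in a single column. Finally, every interval is touched by a cut. This proves the claim.

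Accordingly, define a *block* $B$ over a connected set $X\subset E$ to consist of:

- a connected $X$-pattern with a balanced function of total $1$, whose multiple columns lie in $\Lambda$ and have all four of their edges in $X$;
- a finite set of decorations that meet its support and project into $X$;
- a coin for each multiple column.

We also require that every edge of $X$ be irregular for these data. Formula (8), applied to the balanced functions of $B$, and the coins together define heights on $V(X)$.

We have decomposed a decorated interface into a height function $h$, a packing $\mathcal X$, a block over each $X\in\mathcal X$, and an interval over each remaining edge.

Conversely, take any $h$ and $\mathcal X$. Choose any block with heights $h|_{V(X)}$ over each $X\in\mathcal X$. Over each remaining edge $xy$, choose any interval touched by $(x,h_x)$ and $(y,h_y)$, together with these two cuts. The parts are connected and overlap only in the cuts of single columns. Since $E$ is connected, their union is a connected $E$-pattern.

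A balanced function of total $t$ equals $t$ on each cut in a single column. So such a function on the union is the same thing as an independent choice of one of total $t$ on each block. This has three consequences:

- the union is a decorated interface;
- $d(\Gamma)=\sum_Bd(B)$;
- the heights computed in a block agree with those computed in $\Gamma$.

The decomposition is therefore a bijection.

**Step 3: factorization of the weight.** Let $m(B)$ be the number of cuts of $B$ minus $|V(X)|$. Then $n(\Gamma)=|\Lambda|+\sum_Bm(B)$.

Let $\operatorname{wt}(B)$ be the product of $\varepsilon^{m(B)}q^{d(B)}$, the edge factors in (7), the factors $\mathrm e^{-\lambda_b}$ on its support, the factors $\psi(A)$ of its decorations, and $\frac12$ for each coin. This depends only on $B$. Up to the constant $\varepsilon^{|\Lambda|}$, the weight of a decorated interface is the product of the weights of its blocks and of its intervals over regular edges.

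Over a regular edge $e$, summing over the interval gives

$$\sum_{i,i'\ge0}p^2\mathrm e^{-2\lambda_e}\mathrm e^{-J_e(|\nabla_eh|+i+i')}=c_e\,v_e(\nabla_eh),\qquad c_e=\frac{p^2\mathrm e^{-2\lambda_e}}{(1-\mathrm e^{-J_e})^2}\ge\frac1{30}.$$

Let $w_X(\eta)$ be the total weight of the blocks over $X$, counted modulo vertical translation, whose heights have gradient $\eta$ on $X$, divided by $\prod_{e\in X}c_e$. Then the law of $h$ is $P_F$, with $F$ given by (3).

The reflection $z\mapsto-z$ exchanges $H^\bot$ and $-H^\top$. Reflecting a block and reversing its coins therefore negates its heights and preserves its weight. So $w_X$ is even.

**Step 4: summing over blocks.** Add the decorations to the graph of pieces, each adjacent to the intervals that it meets. Give $A$ the size $|A|$ and the activity $\xi(A)=4|A|\bar\Phi(A)\rho^{-11|\pi(A)|}$. By (11),

$$\sum_{A\ni b}\xi(A)\mathrm e^{u|A|/8}\le4\tau/u .$$

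Together with (9) and $8\tau/u\le u/8$, this shows that Lemma 5 still applies with $a(o)=u|o|/8$.

Consider a block with $m=m(B)$ and with $N$ pieces, of total size $\|B\|$. Every edge of $X$ is irregular, so $|X|\le4m+\sum_A|\pi(A)|$. The block has at most $2|X|+m$ cuts, so $N\le10|X|+5m$. Hence

$$50m+11\sum_A|\pi(A)|\ge|X|+N .$$

Summing over the coins and using $d(B)\le m$, we get

$$\sum_{\text{coins}}\operatorname{wt}(B)\,\mathrm e^{3u\|B\|/4}\le\rho^{50m}\prod_{\text{pieces}}\mathrm e^{2-u|o|/4}\prod_A\xi(A)\rho^{11|\pi(A)|}\le\rho^{|X|}\prod_{\text{pieces}}\xi(o)\prod_A\xi(A).$$

Fix the vertical translation by placing the lowest cut of a chosen column at height $0$. The pieces and decorations form a connected set that contains this cut. Lemma 5 gives

$$\sum_{B\text{ over }X,\text{ modulo translation}}\operatorname{wt}(B)\,\mathrm e^{3u\|B\|/4}\le\rho^{|X|}.\tag{13}$$

The first bound of the proposition follows, since $c_e\ge1/30$. For the second, use $|\eta|_1\le|X|\,\|B\|$ and $\|B\|^2\le Cu^{-2}\mathrm e^{3u\|B\|/4}$. ∎

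## 6. Proof of Theorem 1

### 6.1 Order, and local laws in the bulk

Say that a bulk polymer $\gamma$ *encloses* $v=(x,z)$ if it has cuts in column $x$ both above and below $v$. If it does not, then $f_j(v)=0$ for all balanced $j$ on $\gamma$.

Fix an edge $e\ni x$. If $\gamma$ encloses $v$, its support contains an edge over $e$ at some height $z'$ with $|z'-z|\le|\operatorname{supp}\gamma|$. By (10),

$$\sum_{\gamma\text{ enclosing }v}w(\gamma)\le\tau\sum_{z'}\mathrm e^{-u|z'-z|/2}\le \frac{C\tau}{u}\le\frac1{10}.\tag{14}$$

By (11), the same bound holds for the sum of $|\varphi(\mathcal C)|w^{\mathcal C}$ over clusters that contain such a polymer.

A polymer $\gamma$ is present with probability at most $w(\gamma)$. So in every wired box containing $v$, the vertex $v$ is connected to the boundary with probability at least $9/10$. This proves (a).

Now fix a finite vertex set $U$. Call a bulk polymer *relevant* if it encloses a vertex of $U$, or if its support contains an edge with an endpoint in $U$. By Lemma 9, the interface and the relevant polymers determine the conditional law of the edges within $U$. They also determine the connections among $U\cup\{\top,\bot\}$, and hence the conditional law of the Potts colours on $U$.

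Consider the polymer gas in which a set $\mathcal Q$ of bulk polymers is allowed. For compatible relevant $\gamma_1,\dots,\gamma_n\in\mathcal Q$, the probability that these are exactly the relevant polymers present is

$$\prod_iw(\gamma_i)\cdot\exp\Big(-\sum_{\mathcal C}\varphi(\mathcal C)w^{\mathcal C}\Big).\tag{15}$$

The sum runs over clusters from $\mathcal Q$ that contain a relevant polymer or a polymer incompatible with some $\gamma_i$.

By (11) and the remark after (14), this series is dominated by a convergent series that does not depend on $\mathcal Q$. Moreover, (15) is at most $\prod_iw(\gamma_i)$, which is summable over finite sets of relevant polymers. So (15) defines a probability law for every $\mathcal Q$. This law is continuous in total variation under pointwise convergence of $\mathbf 1_{\mathcal Q}$.

Together with (12), this shows that the limits $M\to\infty$ exist. Under $\mathbb P_L$ and given $\Gamma$, the set $\mathcal Q$ consists of the bulk polymers over $\Lambda_L$ that are compatible with $\Gamma$. For $\phi^1$, $\mu^1$ and $\mu^2$, it consists of all bulk polymers.

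### 6.2 The rough phase

Let $J\le J_0$, so that $u=J$. For small $c_0$, Proposition 10 gives (4), so Theorem 6 applies to $h$.

**Fluctuations.** Let $H\in\{H^\bot,H^\top\}$. Since $h_0$ is chosen by a fair coin,

$$\mathbb P_L(H(0)=k)\le2P_F(h_0=k)\le C/\sqrt{\log L}.$$

By Chebyshev's inequality, this forces $\operatorname{Var}_LH(0)\ge c\log L$ for $L\ge C$. By reflection, $H^\bot(0)$ and $-H^\top(0)$ have the same law. Hence

$$\mathbb E_L[H(0)^2]=E_F[h_0^2]\le CJ^{-2}\log L.$$

**The local thickness is tight.** For $e\in E$, let $Y_e=\|B\|$ if $e$ lies in a block $B$. Otherwise let $Y_e$ be the size of the interval of $\Gamma$ over $e$.

Let $w'\ge0$ be summable on $\mathbb Z^X$, and let $S\subset E\setminus X$. Define

$$F'(\eta)=w'(\eta_X)\sum_{\mathcal X\text{ packing of }S}\ \prod_{X'\in\mathcal X}w_{X'}(\eta_{X'})\prod_{e\notin X\cup\bigcup\mathcal X}v_e(\eta_e).$$

By (6) and Lemma 4, $|\hat F'|\le\|w'\|_1(3/J)^{|X|}2^{|E\setminus S|}\hat F$. So by (2),

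$$Z_{F'}/Z_F\le\|w'\|_1\,(3/J)^{|X|}\,2^{|E\setminus S|}.\tag{16}$$

The probability that there is a block over $X$ with $\|B\|>n$ has this form. Here $S$ is the set of edges that share no vertex with $X$, so $|E\setminus S|\le7|X|$. By (13), $\|w'\|_1\le(30\rho)^{|X|}\mathrm e^{-3un/4}$. Summing (16) over $X\ni e$ gives at most $C\mathrm e^{-3un/4}$.

The probability that $e$ is regular and $Y_e>n$ also has this form. Here $X=\{e\}$, $S=E\setminus\{e\}$ and $\|w'\|_1\le30\sum_{\ell>n}\ell^2\mathrm e^{-J(\ell-2)}$.

Thus $Y_e$ is tight, uniformly in $L$ and $e$.

**Convergence of the Dobrushin state.** Fix $R$, and let $E_R$ be the set of edges that meet $\Lambda_R$. All pieces of $\Gamma$ over $\Lambda_R$ and $E_R$ lie within vertical distance $\sum_{e\in E_R}Y_e$ of $h_0$. This sum is tight, whereas $|h_0|\to\infty$ in probability.

So, with probability tending to $1$, these pieces lie either all above height $R$ or all below height $-R$. The same holds for some sequence $R=R_L\to\infty$. By reflection, each alternative has probability tending to $\frac12$.

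On either event, every fixed bulk polymer is allowed once $L$ is large. By Section 6.1, the conditional law of the relevant polymers converges to their law under $\phi^1$, uniformly over such $\Gamma$. Hence the law of $\omega$ converges to $\phi^1$.

If $\Gamma$ passes below $U$, then $f_j=t(j)$ on $U$ for every balanced $j$ on $\Gamma$. By Lemma 9(2), the connections among $U\cup\{\top\}$ are then those of the wired model with the same bulk polymers, and no vertex of $U$ is connected to $\bot$. So the colours on $U$ converge in law to $\mu^1$. If $\Gamma$ passes above $U$, they converge to $\mu^2$. This proves (b).

### 6.3 The rigid phase

Let $J\ge J_1\ge1$, and consider the pair $(\mathcal X,h)$ with the weights in (3). Extend $h$ by zero to $\mathbb Z^2$.

Call an edge *active* if it lies in $\bigcup\mathcal X$ or if $\nabla_eh\ne0$. Group the active edges into components, two edges being neighbours if they share a vertex or lie on a common unit square.

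For a component $Y$, the function $\mathbf 1_Y\nabla h$ has zero circulation around every unit square. It is therefore the gradient of a height function $h^Y$ that vanishes outside the smallest rectangle containing $Y$. Also $h=\sum_Yh^Y$.

Subtracting $h^Y$ and deleting the members of $\mathcal X$ inside $Y$ gives another admissible pair. This operation removes exactly the factors of the weight that belong to $Y$. A packing is determined by its union, and every edge of $Y$ outside that union has nonzero gradient. So Proposition 10 gives

$$\mathbb P_L(Y\text{ is a component})\le\sum_{T\subset Y}(30\rho)^{|T|}\Big(\frac2{\mathrm e^J-1}\Big)^{|Y\setminus T|}=\Big(30\rho+\frac2{\mathrm e^J-1}\Big)^{|Y|}.$$

At most $C^n$ possible components with $n$ edges have $x$ in their rectangle. For small $c_0$ and large $J_1$, it follows that $x$ lies in no such rectangle with probability at least $9/10$. In that case column $x$ is single and $h_x=0$, so $H^\bot(x)=H^\top(x)=0$.

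In particular, the vertical edge $(x,0)$ is closed with probability at least $9/10$. By (10), the edge $(x,1)$ is closed with probability at most $1/10+\tau<1/2$. In the Potts model, with probability at least $9/10$, the vertex $(x,\frac12)$ has colour $1$ and $(x,-\frac12)$ has colour $2$. These bounds pass to limit points and exclude translation invariance. This proves (c). ∎
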